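\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\E}{\mathbb{E}}

\title{Colouring graphs with no hole of length a power of two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A set $F$ of positive integers is constricting if the graphs with no hole whose length lies in $F$ form a $\chi$-bounded class.
Scott and Seymour conjectured that some set of density zero is constricting.
We prove this by showing that graphs with no hole of length a power of two are $O(\omega)$-colourable, where $\omega$ is the clique number.
This also disproves their competing conjecture that a set is constricting if and only if it has positive lower density.
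Our proof further shows that the sparsest constricting sets have $\Theta(\log^* n)$ elements up to $n$.
\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{hole} in a graph $G$ is an induced cycle of length at least four.
Let $\chi(G)$ and $\omega(G)$ denote the chromatic number and the clique number of $G$.
A class of graphs closed under induced subgraphs is \emph{$\chi$-bounded} if there is a function $f$ with $\chi(G)\le f(\omega(G))$ for all its members $G$.

Which hole lengths are forced by large chromatic number and small clique number?
Following Scott and Seymour~\cite{SS4}, call a set $F$ of positive integers \emph{constricting} if the class of graphs with no hole whose length lies in $F$ is $\chi$-bounded.
No finite set is constricting, because there are graphs of arbitrarily large girth and chromatic number~\cite{Erdos}.
On the other hand, every infinite arithmetic progression is constricting~\cite{SS10}.

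In their 2014 paper on odd holes, Scott and Seymour~\cite{SS1} asked whether a set of lower density zero can be constricting.
They later asked for one of density zero, and for one whose gaps tend to infinity, noting that both questions were open even for triangle-free graphs~\cite[Section 1]{SS4}.
Their survey~\cite[Conjectures 12.5 and 12.6]{Survey} records two incompatible conjectures:
\begin{enumerate}
\item[(a)] a set is constricting if and only if it has positive lower density;
\item[(b)] some set of upper density zero is constricting.
\end{enumerate}
Our main result proves (b), disproves (a), and answers all three questions affirmatively.

\begin{theorem}\label{thm:main}
There is a constant $C$ such that every graph $G$ with no hole of length a power of two satisfies $\chi(G)\le C\omega(G)$.
\end{theorem}

The same proof works for many other sets, including the perfect squares, and it bounds the minimum degree as well as the chromatic number.

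\begin{theorem}\label{thm:general}
Let $F$ be a set of positive integers containing $4$ and an infinite sequence $f_1<f_2<\cdots$ of multiples of $4$ such that $f_{i+1}\le\exp(f_i^{1/9})$ for all large $i$.
Then there is an integer $C$ such that every non-null graph $G$ with no hole whose length lies in $F$ has a vertex of degree less than $C\omega(G)$.
In particular, $\chi(G)\le C\omega(G)$, and $F$ is constricting.
\end{theorem}

This determines, up to a constant factor, how sparse a constricting set can be.
Here $\log^* n$ is the number of times that the logarithm must be applied to $n$ to reach a value at most $1$.

\begin{theorem}\label{thm:sparsest}
Some constricting set has $O(\log^* n)$ elements in $\{1,\dots,n\}$.
Every constricting set has $\Omega(\log^* n)$ elements in $\{1,\dots,n\}$.
\end{theorem}

Our sets all contain $4$, and the proof depends on this.
We return to this point in Section~\ref{sec:conclusion}.

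\subsection{Prior work}

The study of constricting sets began with three conjectures of Gy\'arf\'as~\cite{Gyarfas}, which concern odd holes, long holes, and long odd holes.
They were proved in~\cite{SS1}, \cite{CSS} and~\cite{CSSS}, respectively.
Bonamy, Charbit, and Thomass\'e~\cite{BCT} bounded the chromatic number of graphs with no induced cycle of length divisible by three.
The theorem of Scott and Seymour on arithmetic progressions~\cite{SS10} contains all of these results.
For triangle-free graphs, they also treated every infinite set with bounded gaps~\cite{SS4}.
Each of these sets has positive lower density.

A linear bound is known when all even holes are excluded: Chudnovsky and Seymour~\cite{CS} proved that $\chi(G)\le 2\omega(G)-1$ in that case.
Theorem~\ref{thm:general} retains a linear bound while excluding only $O(\log^* n)$ of the lengths up to $n$.

\paragraph{Cycles that need not be induced.}
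Verstra\"ete~\cite{Verstraete} found a set of density zero that contains a cycle length of every graph of large average degree.
Liu and Montgomery~\cite{LM} showed that the powers of two, and much sparser sets, have this property.
We use their theorem in Section~\ref{sec:lengths}.

\paragraph{Induced subgraphs of large average degree.}
K\"uhn and Osthus~\cite{KO} proved that a graph of large average degree with no $K_{s,s}$ subgraph contains an induced $1$-subdivision of a graph of large average degree; see also Dvo\v{r}\'ak~\cite{Dvorak}.
Our Theorem~\ref{thm:net} is a special case of their result.
Our Lemma~\ref{lem:reduce} can also be obtained by combining a dichotomy of Hunter, Milojevi\'c, Sudakov, and Tomon~\cite{HMST} with a theorem of Gy\'arf\'as, Hubenko, and Solymosi~\cite{GHS}.
We give short proofs of both statements.
What is new here is the use of these tools to determine which sets of hole lengths can be constricting.

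\subsection{Our approach}

Our proof has two stages, which resemble those by which Chudnovsky, Cook, Davies, Oum, and Tan~\cite{CCDOT} coloured t-perfect graphs.
They first get rid of short odd cycles.
They then find an \emph{arithmetic rope}, a cyclic sequence of links, each consisting of two paths, such that any choice of one path from each link gives a hole.
Once a rope has been found, chords play no further part, and only the lengths of the paths matter.

For the first stage, we use the exclusion of holes of length four.
If the minimum degree of $G$ is much larger than $\omega(G)$, then every large set of vertices spans a sparse graph.
A random sample of the vertices therefore contains few triangles, and we can destroy them while keeping the average degree large.
This gives an induced subgraph of girth at least five, and it is the only step that involves the clique number.

For the second stage, a rope is not enough.
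It supplies a bounded number of hole lengths, with no control over their size, and these may all miss a sparse set.
Our paths can also be combined freely, but we arrange them along the edges of a graph $H$ of large average degree instead of around a cycle.
We call the resulting structure a \emph{net} over $H$.
Every cycle of $H$ then gives a hole of exactly twice its length, so the theorem of Liu and Montgomery can be applied to $H$.

\subsection{Organisation}

Section~\ref{sec:prelim} fixes notation and states the two results that we quote.
In Section~\ref{sec:reduce} we state our technical theorem, deduce Theorems~\ref{thm:main} and~\ref{thm:general} from it, and carry out the reduction to girth at least five.
Nets are constructed in Section~\ref{sec:nets}.
In Section~\ref{sec:lengths} we prove the technical theorem and Theorem~\ref{thm:sparsest}.
Section~\ref{sec:conclusion} lists some questions that remain open.

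\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple, and logarithms are natural.
A \emph{$4$-hole} is a hole of length four.
We write $e(G)$ for the number of edges of $G$, and $e(X)$ for $e(G[X])$ when $X\subseteq V(G)$.

The \emph{degeneracy} of a non-null graph is the largest minimum degree of a non-null induced subgraph.
If the degeneracy is at most $d$, then the vertices can be ordered so that each has at most $d$ later neighbours.
Such a graph is $(d+1)$-colourable and has at most $d$ times as many edges as vertices.
We also use the standard fact that a graph of average degree at least $2d$ has an induced subgraph of minimum degree at least $d$.

We quote two theorems.
The first is a qualitative form of a result of Kwan, Letzter, Sudakov, and Tran.

\begin{theorem}[\cite{KLST}]\label{thm:KLST}
For every $d$ there exists $d'$ such that every triangle-free graph of minimum degree at least $d'$ has an induced bipartite subgraph of minimum degree at least $d$.
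\end{theorem}

\begin{theorem}[Liu and Montgomery {\cite[Theorem 1.1]{LM}}]\label{thm:LM}
There exists $d_0$ with the following property.
If a graph $H$ has average degree $d\ge d_0$, then there is some $\ell\ge d/(10\log^{12}d)$ such that $H$ has a cycle of every even length in $[\log^8\ell,\ell]$.
\end{theorem}

\section{Reducing to graphs of girth at least five}\label{sec:reduce}

Our results rest on the following statement.

\begin{theorem}\label{thm:technical}
For every $L\ge 2$ there is an integer $C$ with the following property.
Let $G$ be a non-null graph with no $4$-hole and with minimum degree at least $C\omega(G)$.
Then there is some $\ell\ge L$ such that $G$ has a hole of every length in $[2\log^8\ell,\,2\ell]$ that is divisible by $4$.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:general} assuming Theorem~\ref{thm:technical}]
Choose $i_0$ such that $f_{i+1}\le\exp(f_i^{1/9})$ for all $i\ge i_0$.
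Choose $L\ge2$ such that every $\ell\ge L$ satisfies
\[
f_{i_0}<2\log^8\ell
\qquad\text{and}\qquad
(2\log^8\ell)^{1/9}\le\log\ell .
\]
Let $C$ be given by Theorem~\ref{thm:technical}.

Suppose that a non-null graph $G$ has no hole with length in $F$, but has minimum degree at least $C\omega(G)$.
Since $4\in F$, Theorem~\ref{thm:technical} applies to $G$ and gives some $\ell\ge L$.
Let $i$ be the largest index with $f_i<2\log^8\ell$.
Then $i\ge i_0$, and so
\[
2\log^8\ell\le f_{i+1}\le\exp\bigl((2\log^8\ell)^{1/9}\bigr)\le\ell .
\]
As $f_{i+1}$ is divisible by $4$, the graph $G$ has a hole of length $f_{i+1}$, a contradiction.

This proves the bound on the minimum degree in Theorem~\ref{thm:general}.
It applies to every non-null induced subgraph of $G$, so $G$ has degeneracy at most $C\omega(G)-1$, and hence $\chi(G)\le C\omega(G)$.
Theorem~\ref{thm:main} is the case $f_i=2^{i+1}$.
\end{proof}

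In the rest of this section we remove the triangles from a graph with no $4$-hole.
We first need to know that such a graph is sparse when its clique number is small.
A sharper estimate is given in~\cite{GHS}.

\begin{lemma}\label{lem:sparse}
Let $t\ge2$, $\omega\ge1$ and $d\ge t^3\omega$ be integers.
If a graph $H$ has at most $d$ vertices, no $4$-hole, and clique number at most $\omega$, then $e(H)\le 2d^2/t$.
\end{lemma}

\begin{proof}
Suppose that $e(H)>2d^2/t$.
Repeatedly delete vertices of degree at most $2d/t$.
This removes at most $2d^2/t$ edges, so it leaves a non-null induced subgraph $J$ of minimum degree greater than $2d/t$.
Since there is no $4$-hole, the common neighbours of two non-adjacent vertices form a clique, and so there are at most $\omega$ of them.

If $J$ has a stable set $\{s_1,\dots,s_t\}$, then
\[
d\ge\Bigl|\bigcup_{i=1}^t N_J(s_i)\Bigr|>t\cdot\frac{2d}{t}-\binom t2\omega ,
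\]
contrary to $d\ge t^3\omega$.
So a maximum stable set $S$ of $J$ has size at most $t-1$.
Every vertex of $J$ outside $S$ has a neighbour in $S$.
For each $s\in S$, the vertices whose only neighbour in $S$ is $s$ form a clique together with $s$, since two non-adjacent ones could replace $s$ in $S$.
Every other vertex is a common neighbour of two members of $S$.
Therefore
\[
|V(J)|\le\Bigl(|S|+\binom{|S|}2\Bigr)\omega\le\binom t2\omega .
\]
But $|V(J)|>2d/t\ge2t^2\omega$, a contradiction.
\end{proof}

In the next proof we destroy each triangle of a random sample by deleting its first vertex in a degeneracy ordering.
Deleting vertices in this way keeps the loss of edges under control even if the degrees are very uneven.

\begin{lemma}\label{lem:reduce}
For every positive integer $k$ there is an integer $C$ such that every non-null graph $G$ with no $4$-hole and minimum degree at least $C\omega(G)$ has an induced subgraph of girth at least five and average degree greater than $k$.
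\end{lemma}

\begin{proof}
Let $K=4k$, $t=24K^2$ and $C=t^3$.
Let $d$ be the degeneracy of $G$, so that $d\ge t^3\omega(G)$.
By passing to an induced subgraph, we may assume that $G$ has minimum degree $d$.
Write $n=|V(G)|$ and $m=e(G)$; then $dn\le 2m$.

Order the vertices so that, for each $v$, the set $N^+(v)$ of its later neighbours has size at most $d$.
By Lemma~\ref{lem:sparse},
\begin{equation}\label{eq:sparse}
e(N^+(v))\le 2d^2/t\qquad\text{for every vertex }v.
\end{equation}
Let $p=K/d$, which is at most $1$.
Let $U$ contain each vertex independently with probability $p$, and put
\[
W=\{v\in U: N^+(v)\cap U\text{ is stable}\}.
\]
The first vertex of a triangle in $G[U]$ does not belong to $W$, so $G[W]$ is triangle-free.
It also has no $4$-hole, and hence it has girth at least five.

Consider an edge $uv$ with $v\in N^+(u)$, and let $c(u,v)$ be the number of neighbours of $v$ in $N^+(u)$.
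Condition on the event $u,v\in U$.
If $u$ or $v$ is not in $W$, then one of the following occurs.
\begin{itemize}
\item Both ends of some edge of $G[N^+(v)]$ lie in $U$. Neither $u$ nor $v$ belongs to $N^+(v)$, so by~\eqref{eq:sparse} this has probability at most $2p^2d^2/t=2K^2/t$.
\item Both ends of some edge of $G[N^+(u)\setminus\{v\}]$ lie in $U$. This also has probability at most $2K^2/t$.
\item Some neighbour of $v$ in $N^+(u)$ lies in $U$. This has probability at most $p\,c(u,v)$.
\end{itemize}
For each $u$, we have $\sum_{v\in N^+(u)}c(u,v)=2e(N^+(u))\le4d^2/t$.
Summing over all edges and using $pd=K$ and $dn\le2m$, we obtain
\[
\E\, e(W)\ge p^2\Bigl(m-\frac{4K^2m}{t}-\frac{4pd^2n}{t}\Bigr)
\ge p^2m\Bigl(1-\frac{4K^2+8K}{t}\Bigr)\ge\frac{p^2m}{2}\ge\frac{p^2dn}{4}=kpn .
\]
Since $\E|W|\le pn$, the expectation of $2e(W)-k|W|$ is positive.
For an outcome in which this quantity is positive, $W$ is non-empty and $G[W]$ has average degree greater than $k$.
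\end{proof}

\section{Nets}\label{sec:nets}

Let $H$ be a graph.
A \emph{net over $H$} in a graph $G$ is an induced subgraph of $G$ isomorphic to the graph obtained from $H$ by replacing every edge $e$ with a path $Q_e$ of length two.
A net shares with an arithmetic rope the property that its paths can be combined without creating chords.

\begin{lemma}\label{lem:lift}
If $G$ contains a net over $H$, and $H$ has a cycle of length $j$, then $G$ has a hole of length $2j$.
\end{lemma}

\begin{proof}
Take the union of the paths $Q_e$ over the edges $e$ of the cycle.
This is a cycle of length $2j\ge6$.
Every edge of the net is incident with the middle vertex of some $Q_e$, and a middle vertex has degree two in the net.
So the cycle has no chord in the net, and therefore none in $G$.
\end{proof}

This section proves the following case of the theorem of K\"uhn and Osthus~\cite{KO}.

\begin{theorem}\label{thm:net}
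For every $D$ there is an integer $k$ such that every graph of girth at least five and average degree at least $k$ contains a net over a graph of average degree at least $D$.
\end{theorem}

We first treat bipartite graphs, where a standard sampling argument suffices.

\begin{lemma}\label{lem:bipartite}
Let $d\ge2$ be an integer.
Every non-null bipartite graph $G$ with no cycle of length four and with minimum degree at least $d$ contains a net over a graph of average degree greater than $d/128$.
\end{lemma}

\begin{proof}
By increasing $d$ and passing to an induced subgraph, we may assume that both the degeneracy and the minimum degree of $G$ equal $d$.
Let $(A,B)$ be a bipartition with $|A|\ge|B|$.
Then $e(G)\le d|V(G)|\le2d|A|$.
Hence the set $A_0$ of vertices in $A$ of degree at most $4d$ satisfies $|A_0|\ge|A|/2\ge|B|/2$.

Let $B'$ contain each vertex of $B$ independently with probability $p=1/(4d)$.
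Let $A'$ be the set of vertices in $A_0$ with exactly two neighbours in $B'$.
Each vertex of $A_0$ has degree between $d$ and $4d$, so it lies in $A'$ with probability at least
\[
\binom d2p^2(1-p)^{4d}\ge\frac{d^2}{4}\cdot\frac1{16d^2}\cdot\frac14=\frac1{256}.
\]
It follows that
\[
\E\bigl(256|A'|-d|B'|\bigr)\ge\frac{|B|}2-\frac{|B|}4>0 .
\]
Fix an outcome with $256|A'|>d|B'|$.
Then $A'$ is non-empty, and so is $B'$.

Define a graph $H$ on $B'$ by joining, for each $a\in A'$, the two neighbours of $a$ in $B'$.
Distinct vertices of $A'$ give distinct edges, because $G$ has no cycle of length four.
Since $A'$ and $B'$ are stable, $G[A'\cup B']$ is a net over $H$.
The average degree of $H$ is $2|A'|/|B'|>d/128$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:net}]
Let $d\ge\max\{2,128D\}$ be an integer, let $d'$ be given by Theorem~\ref{thm:KLST}, and let $k\ge2d'$ be an integer.
A graph of girth at least five and average degree at least $k$ has an induced subgraph of minimum degree at least $d'$.
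This subgraph is triangle-free, so it has an induced bipartite subgraph of minimum degree at least $d$.
Now apply Lemma~\ref{lem:bipartite}.
\end{proof}

\section{Holes of prescribed length}\label{sec:lengths}

We can now put the two stages together.

\begin{proof}[Proof of Theorem~\ref{thm:technical}]
Let $d_0$ be as in Theorem~\ref{thm:LM}.
Choose $D\ge\max\{d_0,2\}$ such that $x/(10\log^{12}x)\ge L$ for all $x\ge D$.
Let $k\ge1$ be given by Theorem~\ref{thm:net} for this $D$, and let $C$ be given by Lemma~\ref{lem:reduce} for this $k$.

Let $G$ be a non-null graph with no $4$-hole and with minimum degree at least $C\omega(G)$.
By Lemma~\ref{lem:reduce}, it has an induced subgraph of girth at least five and average degree greater than $k$.
By Theorem~\ref{thm:net}, this subgraph, and hence $G$, contains a net over a graph $H$ of average degree at least $D$.
By Theorem~\ref{thm:LM}, there is some $\ell\ge L$ such that $H$ has a cycle of every even length in $[\log^8\ell,\ell]$.
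Lemma~\ref{lem:lift} turns these cycles into holes of $G$ of every length in $[2\log^8\ell,2\ell]$ that is divisible by $4$.
\end{proof}

It remains to prove Theorem~\ref{thm:sparsest}.
Its lower bound is a quantitative form of the example given by Scott and Seymour~\cite{SS4} of an infinite set that is not constricting.
We need the number of vertices in the construction of Erd\H{o}s~\cite{Erdos}, so we recall the calculation.

\begin{lemma}\label{lem:girth}
For all integers $c\ge1$ and $g\ge3$, there is a graph with girth greater than $g$, chromatic number greater than $c$, and at most $(64c^2)^g$ vertices.
\end{lemma}

\begin{proof}
Let $d=16c^2$ and $n=4d^g$, so that $n\le(64c^2)^g$.
Take the random graph on $n$ vertices with edge probability $d/n$.
The number $a=n/(2c)$ is an integer and is at least $2$.
The probability that there is a stable set of size $a$ is at most
\[
2^n\exp\Bigl(-\frac dn\binom a2\Bigr)\le2^n\exp\Bigl(-\frac dn\cdot\frac{a^2}{4}\Bigr)=(2/\mathrm{e})^n<\frac12 .
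\]
The expected number of cycles of length at most $g$ is at most $\sum_{j=3}^g d^j/(2j)<d^g=n/4$.
By Markov's inequality, some outcome has fewer than $n/2$ such cycles and no stable set of size $a$.
Delete a vertex from each of these cycles.
More than $n/2=ca$ vertices remain, so the remaining graph has chromatic number greater than $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparsest}]
For the upper bound, let $\phi(x)$ be the largest multiple of $4$ that is at most $\exp(x^{1/9})$.
Choose a multiple $f_1$ of $4$ so large that $\phi(x)\ge x^{10}$ and $\exp(x^{10/9})-4\ge \mathrm{e}^x$ for all $x\ge f_1$.
Put $f_{i+1}=\phi(f_i)$ for $i\ge1$.
By Theorem~\ref{thm:general}, the set $\{4,f_1,f_2,\dots\}$ is constricting.
Since $f_{i+2}\ge\exp(f_i^{10/9})-4\ge\exp(f_i)$ for all $i$, this set has $O(\log^* n)$ elements up to $n$.

For the lower bound, let $F$ be constricting.
Then there is an integer $c\ge1$ such that every triangle-free graph of chromatic number greater than $c$ has a hole with length in $F$.
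Let $K=64c^2$.
For every $g\ge3$, the graph in Lemma~\ref{lem:girth} has such a hole, so $F$ meets the interval $(g,K^g]$.
Put $g_0=3$ and $g_{i+1}=K^{g_i}$.
Then $F$ has at least $i$ elements up to $g_i$.
Also $\log^* g_{i+1}\le\log^* g_i+O(1)$, where the implied constant depends only on $K$.
Hence $F$ has $\Omega(\log^* n)$ elements up to $n$.
\end{proof}

\section{Concluding remarks and open problems}\label{sec:conclusion}

We have not tried to make the constant in Theorem~\ref{thm:main} small.
The hypothesis $4\in F$ cannot be dropped from the degree bound in Theorem~\ref{thm:general}, since complete bipartite graphs have large minimum degree and all their holes have length four.
These graphs have small chromatic number, so they leave the following question open.

\begin{problem}
Is there a constricting set of density zero that remains constricting after any finitely many of its elements are removed?
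\end{problem}

The holes that we find have length divisible by $4$.
Minimum degree alone cannot force an odd hole, so any result about odd lengths must use the chromatic number more directly.
The arithmetic ropes of~\cite{CCDOT} control parity, and nets control size.
It would be interesting to find a structure that does both.

\begin{problem}
Is the set consisting of $4$ and all the primes constricting?
\end{problem}

Finally, our results refute the ``only if'' part of conjecture (a).
They do not decide whether every set of positive lower density is constricting.

\begin{thebibliography}{99}

\bibitem{BCT} M. Bonamy, P. Charbit, and S. Thomass\'e. Graphs with large chromatic number induce $3k$-cycles. arXiv:1408.2172, 2014.

\bibitem{CCDOT} M. Chudnovsky, L. Cook, J. Davies, S. Oum, and J. Tan. Colouring t-perfect graphs. arXiv preprint, 2024.

\bibitem{CSS} M. Chudnovsky, A. Scott, and P. Seymour. Induced subgraphs of graphs with large chromatic number. III. Long holes. \emph{Combinatorica} 37 (2017).

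\bibitem{CSSS} M. Chudnovsky, A. Scott, P. Seymour, and S. Spirkl. Induced subgraphs of graphs with large chromatic number. VIII. Long odd holes. \emph{J. Combin. Theory Ser. B} 140 (2020).

\bibitem{CS} M. Chudnovsky and P. Seymour. Even-hole-free graphs still have bisimplicial vertices. \emph{J. Combin. Theory Ser. B} 161 (2023).

\bibitem{Dvorak} Z. Dvo\v{r}\'ak. Induced subdivisions and bounded expansion. \emph{European J. Combin.} 69 (2018).

\bibitem{Erdos} P. Erd\H{o}s. Graph theory and probability. \emph{Canad. J. Math.} 11 (1959).

\bibitem{Gyarfas} A. Gy\'arf\'as. Problems from the world surrounding perfect graphs. \emph{Zastos. Mat.} 19 (1987).

\bibitem{GHS} A. Gy\'arf\'as, A. Hubenko, and J. Solymosi. Large cliques in $C_4$-free graphs. \emph{Combinatorica} 22 (2002).

\bibitem{HMST} Z. Hunter, A. Milojevi\'c, B. Sudakov, and I. Tomon. $C_4$-free subgraphs of high degree with geometric applications. arXiv preprint, 2025.

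\bibitem{KO} D. K\"uhn and D. Osthus. Induced subdivisions in $K_{s,s}$-free graphs of large average degree. \emph{Combinatorica} 24 (2004).

\bibitem{KLST} M. Kwan, S. Letzter, B. Sudakov, and T. Tran. Dense induced bipartite subgraphs in triangle-free graphs. \emph{Combinatorica} 40 (2020).

\bibitem{LM} H. Liu and R. Montgomery. A solution to Erd\H{o}s and Hajnal's odd cycle problem. \emph{J. Amer. Math. Soc.} 36 (2023).

\bibitem{SS1} A. Scott and P. Seymour. Induced subgraphs of graphs with large chromatic number. I. Odd holes. \emph{J. Combin. Theory Ser. B} 121 (2016); arXiv:1410.4118.

\bibitem{SS4} A. Scott and P. Seymour. Induced subgraphs of graphs with large chromatic number. IV. Consecutive holes. \emph{J. Combin. Theory Ser. B} 132 (2018); arXiv:1509.06563.

\bibitem{SS10} A. Scott and P. Seymour. Induced subgraphs of graphs with large chromatic number. X. Holes of specific residue. \emph{Combinatorica} 39 (2019).

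\bibitem{Survey} A. Scott and P. Seymour. A survey of $\chi$-boundedness. \emph{J. Graph Theory} 95 (2020). Numbering as in arXiv:1812.07500.

\bibitem{Verstraete} J. Verstra\"ete. Unavoidable cycle lengths in graphs. \emph{J. Graph Theory} 49 (2005).

\end{thebibliography}

\end{document}
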